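\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newenvironment{reptheorem}[1]{\def\rep@title{Theorem \ref{#1}}\begin{rep@theorem}}{\end{rep@theorem}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{que}[theorem]{Question}

\renewcommand{\phi}{\varphi}
\newcommand{\Sa}{\mathrm{Sa}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Bd}{\mathrm{Bd}}

\begin{document}
\title{Proximal flows and polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the universal minimal proximal flow $\Pi(G)$ of a Polish group $G$. When $\Pi(G)$ has a comeager orbit, we show that its stabilizers are strongly amenable, answering a question of Zucker. We then ask which locally compact groups are strongly amenable. We show that a compactly generated unimodular group is strongly amenable iff it has polynomial growth, and we characterize the strongly amenable Lie groups. This extends the theorem of Frisch, Tamuz, and Vahidi Ferdowsi on discrete groups. Unimodularity cannot be dropped: the stabilizer of an end of a regular tree is strongly amenable and has exponential growth. It follows that strong amenability is not preserved by direct products, and that the boundary of a regular tree is the universal minimal proximal flow of its automorphism group.
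\end{abstract}

\section{Introduction}

Let $G$ be a Polish group. By a \emph{$G$-flow} we mean a continuous right action of $G$ on a non-empty compact Hausdorff space $X$. The flow is \emph{minimal} if all of its orbits are dense, and \emph{proximal} if every orbit closure in $X\times X$ meets the diagonal. Glasner \cite{G1} showed that there is a \emph{universal minimal proximal flow} $\Pi(G)$, which has every minimal proximal $G$-flow as a factor. He called $G$ \emph{strongly amenable} when $\Pi(G)$ is a point. Nilpotent groups are strongly amenable and strongly amenable groups are amenable, but solvable groups need not be strongly amenable \cite{G1,G2}.

The flow $\Pi(G)$ lies between the universal minimal flow $M(G)$ and the Furstenberg boundary $\Pi_s(G)$. Zucker \cite{Z} proved that if one of these three flows has a comeager orbit, then it is the Samuel compactification $\Sa(H\backslash G)$ of a coset space. He showed that $H$ is extremely amenable in the case of $M(G)$ and amenable in the case of $\Pi_s(G)$, and asked whether $H$ is strongly amenable in the case of $\Pi(G)$ (\cite{Z}, Question 7.6). Related structure theorems appear in \cite{MNT} when $M(G)$ is metrizable and in \cite{BZ} when $M(G)$ has a comeager orbit. Our first theorem answers the question.

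\begin{reptheorem}{Thm:Comeager}
Let $H$ be a closed subgroup of a Polish group $G$ with $\Sa(H\backslash G)$ minimal and proximal. Then $\Sa(H\backslash G)\cong \Pi(G)$ iff $H$ is strongly amenable.
\end{reptheorem}

To apply this, one needs to know which groups are strongly amenable. For countable discrete groups, this problem was solved by Frisch, Tamuz, and Vahidi Ferdowsi.

\begin{fact}[\cite{FTV}]\label{Fact:FTV}
A countable group is strongly amenable iff each of its non-trivial quotients has a non-trivial finite conjugacy class. A finitely generated group is strongly amenable iff it is virtually nilpotent.
\end{fact}

Our main theorem treats locally compact groups. A group generated by a compact neighborhood $\Sigma$ of the identity has \emph{polynomial growth} if the Haar measure of $\Sigma^n$ is bounded by a polynomial in $n$.

\begin{reptheorem}{Thm:Main}
Let $G$ be a compactly generated locally compact group. The following are equivalent.
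\begin{enumerate}
\item $G$ has polynomial growth.
\item $G$ is unimodular and strongly amenable.
\item $G\times G$ is strongly amenable.
\end{enumerate}
If $G$ is a Lie group or is almost connected, these hold iff $G$ is strongly amenable.
\end{reptheorem}

For Lie groups we do not need compact generation. Call $g\in G$ \emph{bounded} if its conjugacy class has compact closure, and write $\Bd(G)$ for the subgroup of bounded elements. The zero-dimensional case of the next theorem is the result of \cite{FTV}.

\begin{reptheorem}{Thm:Lie}
A Lie group $G$ acts faithfully on $\Pi(G)$ iff $\Bd(G)$ is trivial. Hence $G$ is strongly amenable iff each non-trivial quotient of $G$ has a non-trivial bounded element.
\end{reptheorem}

One would expect these criteria to hold for every locally compact group. They do not.

\begin{reptheorem}{Thm:Tree}
Let $T$ be a regular tree of finite degree at least $3$, let $P\subseteq \Aut(T)$ be the stabilizer of an end, and let $W\subseteq P$ be the subgroup preserving each horocycle. Then $P$ and $W$ are strongly amenable.
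\end{reptheorem}

The group $P$ is compactly generated, has exponential growth, and has no non-trivial bounded element. By Theorem~\ref{Thm:Main}, $P\times P$ is not strongly amenable. We also obtain $\Pi(\Aut(T))\cong\partial T$. By contrast, for a compactly generated Lie group, $\Pi(G)$ is either a point or non-metrizable with all orbits meager (Corollary~\ref{Cor:Dichotomy}). We do not obtain a criterion covering all locally compact groups; see Question~\ref{Que:Trees}.

From \cite{FTV} we take the idea of a \emph{witness}, a sparse set any two translates of which meet, and the idea of forcing proximality by writing a fixed pattern at the points of a witness. Our use of the local lemma to hit all translates of a finite set follows Bernshteyn \cite{Be}. The new issue for non-discrete groups is that many different translates of a finite set can pass through one point. We construct witnesses when their number is subexponential, and the group $P$ shows that some such hypothesis is needed.

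\subsection*{Notation}

All groups are Polish. In particular, locally compact groups and Lie groups are second countable, and countable discrete groups are Lie groups. Quotients are by closed normal subgroups, and $G^\circ$ is the identity component of $G$.

We let $d$ be a compatible left-invariant metric on $G$, and write $|g| = d(1,g)$ and $B_r = \{g: |g|\leq r\}$. When $G$ is locally compact, we take $d$ so that every $B_r$ is compact \cite{St}. A set is \emph{$r$-separated} if distinct points have distance greater than $r$. So every point of $G$ is within distance $r$ of a maximal $r$-separated set.

We write $\Lip(G)$ for the compact space of $1$-Lipschitz maps $G\to[0,1]$ under pointwise convergence. It is a $G$-flow via $(\phi\cdot g)(t) = \phi(gt)$.

\section{Proximal flows and MHP flows}

We gather here the dynamical background, starting with standard facts from \cite{G1}.

\begin{fact}\label{Fact:Prox}\mbox{}
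\begin{enumerate}
\item If $x_1,\dots,x_n$ lie in a proximal flow, there is a net $g_i$ from $G$ along which $x_1g_i,\dots,x_ng_i$ have a common limit.
\item A $G$-map from a minimal proximal flow to $\Pi(G)$ is an isomorphism.
\item Strong amenability passes to quotients and implies amenability.
\end{enumerate}
\end{fact}

If $K\subseteq G$ is a compact normal subgroup and $X$ is a minimal proximal $G$-flow, then the orbit space $X/K$ is a minimal proximal $G/K$-flow.

Following \cite{Z}, a $G$-flow $X$ is \emph{maximally highly proximal}, or \emph{MHP}, if $\overline{A}\subseteq \mathrm{int}(\overline{AU})$ for every open $A\subseteq X$ and every neighborhood $U$ of the identity.

\begin{fact}[\cite{Z}]\label{Fact:Zucker}\mbox{}
\begin{enumerate}
\item $\Pi(G)$ is MHP (Lemma 7.3).
\item An MHP flow has a comeager orbit iff it has the form $\Sa(H\backslash G)$ for a closed subgroup $H$. This holds for every minimal metrizable MHP flow (Theorems 5.3 and 5.5).
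\item If $\Sa(H\backslash G)$ is minimal, then $H$ acts proximally on every proximal $G$-flow (Lemma 7.4). If in addition $G$ is locally compact, then $H$ is cocompact (remark after Theorem 7.5).
\end{enumerate}
\end{fact}

We will also use that $H\backslash G$ embeds topologically in $\Sa(H\backslash G)$, and that $\Sa(H\backslash G)$ maps to every $G$-flow with an $H$-fixed point.

\section{Comeager orbits in $\Pi(G)$}

To prove Theorem~\ref{Thm:Comeager}, we will realize a non-trivial factor of $\Pi(H)$ as the fiber over $H$ in an extension of $\Sa(H\backslash G)$. The natural formula for doing so gives only semi-continuous functions. The MHP property repairs this.

\begin{lemma}\label{Lem:Regularize}
Let $Y$ be an MHP $H$-flow, and let $u\colon Y\to [0,1]$ be upper semi-continuous with $\sup_y|u(yh)-u(y)|\to 0$ as $h\to 1$. Then
$$\tilde{u}(y) := \sup\{\inf u[A] : A \text{ an open neighborhood of } y\}$$
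is continuous.
\end{lemma}

\begin{proof}
The function $\tilde u$ is lower semi-continuous by definition. Suppose $\tilde u(y)<r$, and let $\epsilon>0$. The set $A = \{u<r\}$ is open, and $y\in \overline{A}$. Choose a neighborhood $U$ of the identity with $u<r+\epsilon$ on $AU$. Then $\tilde u\leq r+\epsilon$ on $\overline{AU}$, which is a neighborhood of $y$ since $Y$ is MHP.
\end{proof}

\begin{theorem}\label{Thm:Comeager}
Let $H$ be a closed subgroup of a Polish group $G$ with $\Sa(H\backslash G)$ minimal and proximal. Then $\Sa(H\backslash G)\cong \Pi(G)$ iff $H$ is strongly amenable.
\end{theorem}

\begin{proof}
The implication from right to left is Theorem 7.5(3) of \cite{Z}. For the other, suppose $\Sa(H\backslash G)\cong\Pi(G)$ but $Y = \Pi(H)$ is not a point. Take a continuous $f\colon Y\to[0,1]$ attaining both $0$ and $1$. Rescale $d$ so that $|f(yh)-f(y)|\leq 1/3$ for all $y\in Y$ and $h\in H\cap B_1$. For $g\in G$, set
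$$u_g(y) = \min\Big(1,\ \inf_{h\in H}\big(f(yh)+d(h,g)\big)\Big).$$
Each $u_g$ is upper semi-continuous, and for $h\in H$ and $g,g'\in G$ we have
\begin{equation}\label{Eq:Induce}
u_g(yh) = u_{hg}(y),\qquad |u_g-u_{g'}|\leq d(g,g'),\qquad f-1/3\leq u_1\leq f.
\end{equation}
In particular $|u_g(yh)-u_g(y)|\leq d(hg,g)$, so $\tilde u_g$ is continuous by Lemma~\ref{Lem:Regularize}. The functions $\tilde u_g$ also satisfy (\ref{Eq:Induce}). Hence $\iota(y)(g) := \tilde u_g(y)$ defines a non-constant $H$-map $\iota\colon Y\to\Lip(G)$.

Let $Z\subseteq \Sa(H\backslash G)\times\Lip(G)$ be the closure of $\{(Hg,\iota(y)\cdot g): y\in Y, g\in G\}$. The fiber of $Z$ over $H$ is $\{H\}\times\iota[Y]$. Indeed, if $Hg_i\to H$, we can write $g_i = h_iv_i$ with $h_i\in H$ and $v_i\to 1$. Then every cluster point of $\iota(y_i)\cdot g_i = \iota(y_ih_i)\cdot v_i$ lies in $\iota[Y]$.

Since $\Sa(H\backslash G)$ is proximal and minimal, the orbit closure of any pair from $Z$ contains a pair from this fiber. As $H$ acts proximally on the fiber, $Z$ is proximal. By Fact~\ref{Fact:Prox}(2), a minimal subflow of $Z$ projects isomorphically onto $\Sa(H\backslash G)$, so its unique point over $H$ is $H$-fixed. But $\iota[Y]$ is a minimal $H$-flow with more than one point, a contradiction.
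\end{proof}

\begin{cor}\label{Cor:Comeager}
$\Pi(G)$ has a comeager orbit iff $G$ has a strongly amenable closed subgroup $H$ with $\Sa(H\backslash G)$ minimal.
\end{cor}

\begin{proof}
One direction is Fact~\ref{Fact:Zucker} with Theorem~\ref{Thm:Comeager}. Conversely, such an $H$ fixes a point of $\Pi(G)$ by Fact~\ref{Fact:Zucker}(3), so $\Pi(G)$ is a factor of $\Sa(H\backslash G)$. Factors of minimal flows with a comeager orbit have a comeager orbit (\cite{AKL}, Proposition 14.1).
\end{proof}

\section{Bounded conjugacy classes}

From here on, $G$ is locally compact. We need two results from structure theory. Call an element \emph{periodic} if it lies in a compact subgroup.

\begin{fact}[Wang \cite{Wa}, Wu--Yu \cite{WY}]\label{Fact:Bounded}
The commutator of two bounded elements is periodic. A compact, conjugation-invariant set of periodic elements generates a subgroup with compact closure.
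\end{fact}

\begin{fact}[Reid--Wesolek \cite{RW}]\label{Fact:Chains}
Let $G$ be compactly generated, let $(N_i)$ be a chain of closed normal subgroups, and set $N = \overline{\bigcup_i N_i}$. Then for some $i$, the group $N/N_i$ has a compact open subgroup which is normal in $G/N_i$.
\end{fact}

\begin{lemma}\label{Lem:ClosedBounded}
If $\Bd(G)$ is non-trivial, then it contains a non-trivial closed normal subgroup of $G$.
\end{lemma}

\begin{proof}
We may assume that $G$ has no non-trivial compact normal subgroup. Let $C$ be the closure of the conjugacy class of a non-trivial bounded element, and set $A = \overline{\langle C\rangle}$. By Fact~\ref{Fact:Bounded}, the elements of $C$ commute. So $A$ is a compactly generated abelian group with trivial maximal compact subgroup, and $A\cong\mathbb{R}^a\times\mathbb{Z}^b$. Conjugation on $A$ extends to a linear action on $\mathbb{R}^{a+b}$. The vectors with bounded orbit form a subspace containing $C$, and hence containing $A$.
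\end{proof}

Call a closed normal subgroup $A\subseteq\Bd(G)$ \emph{isometric} if $G$ acts on $A$ by conjugation preserving some compatible metric.

\begin{lemma}\label{Lem:Isometric}
An isometric subgroup acts trivially on every minimal proximal $G$-flow.
\end{lemma}

\begin{proof}
Let $A$ be isometric and let $X$ be minimal and proximal. Let $\Theta\subseteq A^A$ be the closure of the set of maps $a\mapsto g^{-1}ag$. It is compact since $A\subseteq\Bd(G)$. Each $\theta\in\Theta$ is an isometry taking the compact closure of each conjugacy class into itself, hence onto itself. So $\theta[A] = A$.

Fix $x\in X$ and a finite $F\subseteq A$. Apply Fact~\ref{Fact:Prox}(1) to $\{x\}\cup xF$. As $xag = (xg)(g^{-1}ag)$, we obtain $z\in X$ and $\theta\in\Theta$ with $z\theta(a) = z$ for all $a\in F$. By compactness, one pair $(z,\theta)$ works for all $a\in A$. So the $A$-fixed points form a non-empty closed invariant set, which must be $X$.
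\end{proof}

\begin{lemma}\label{Lem:AlmostIsometric}
Let $A\subseteq \Bd(G)$ be a closed normal subgroup. Then conjugation by $G$ preserves the Haar measure of $A$. Furthermore, there is a compact subgroup $K\subseteq A$, normal in $G$, with $A/K$ isometric in $G/K$.
\end{lemma}

\begin{proof}
Let $\mu$ be a left Haar measure on $A$. The compact invariant sets $\{a\in A: \forall g\ g^{-1}ag\in B_n\}$ cover $A$, so one of them, say $C$, has $0<\mu(C)<\infty$. Conjugation scales $\mu$ and fixes $C$, so it preserves $\mu$. The function $\ell(a) = \mu(aC\triangle C)$ is therefore a continuous, conjugation-invariant pseudo-norm on $A$. The set $\{\ell\leq\mu(C)\}$ is contained in $CC^{-1}$, so is compact. Hence $K = \{\ell = 0\}$ is compact, and $\ell$ induces a compatible invariant metric on $A/K$.
\end{proof}

Recall that if $G$ is unimodular and preserves the Haar measure of a closed normal subgroup $A$, then $G/A$ is unimodular. We next record what we use about growth.

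\begin{fact}\label{Fact:Growth}
Let $G$ be compactly generated.
\begin{enumerate}
\item (Losert \cite{L2}) $G$ has polynomial growth iff there are closed normal subgroups $1 = G_0\subseteq\dots\subseteq G_m = G$ with $G_{j+1}/G_j\subseteq\Bd(G/G_j)$ for all $j<m$.
\item (Losert \cite{L1}, using Gromov's theorem) If $G$ has polynomial growth, then it has an open normal subgroup $N$ with $N/G^\circ$ compact and $G/N$ finitely generated and virtually nilpotent.
\item (\cite{Gu}; \cite{CH}) Groups of polynomial growth are unimodular. Closed cocompact subgroups of $G$ are compactly generated. Passing to such a subgroup, or to a quotient by a compact normal subgroup, does not affect whether the growth is polynomial.
\item (\cite{CH}, Ch.\ 8) If $G/N$ has polynomial growth, then it is compactly presented, so $N$ is generated as a normal subgroup by a compact set.
\end{enumerate}
\end{fact}

\begin{prop}\label{Prop:Quotient}
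Suppose $G$ is compactly generated and does not have polynomial growth. Then $G$ has a non-trivial quotient $Q$ with $\Bd(Q)$ trivial. If $G$ is unimodular, we can take $Q$ unimodular.
\end{prop}

\begin{proof}
Let $\mathcal{N}$ consist of the closed normal subgroups $N$ such that $G/N$ does not have polynomial growth, and is unimodular if $G$ is. Let $(N_i)$ be a chain in $\mathcal{N}$; we show that $N = \overline{\bigcup_i N_i}\in\mathcal N$. By Fact~\ref{Fact:Chains}, after dividing by some $N_i$, we may assume that $N$ has a compact open subgroup $K$ normal in $G$. So $G$ preserves the Haar measure of $N$, which takes care of unimodularity. The open subgroup $\bigcup_j N_jK$ of $N$ is dense, so equals $N$. If $G/N$ had polynomial growth, Fact~\ref{Fact:Growth}(4) would give $N = N_jK$ for some $j$. Then $N/N_j$ would be compact and $G/N_j$ would have polynomial growth, a contradiction.

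By Zorn's lemma, take a maximal $N\in\mathcal{N}$, and set $Q = G/N$. If $\Bd(Q)$ is non-trivial, let $A\subseteq\Bd(Q)$ be as in Lemma~\ref{Lem:ClosedBounded}. By Lemma~\ref{Lem:AlmostIsometric} and maximality, $Q/A$ has polynomial growth. Then so does $Q$ by Fact~\ref{Fact:Growth}(1), a contradiction.
\end{proof}

\section{Groups of polynomial growth}

In this section we show that groups of polynomial growth are strongly amenable. The difficulty is that compact normal subgroups need not be isometric. We use the following theorem of Hall.

\begin{fact}[\cite{Ha}]\label{Fact:Hall}
If $\Gamma$ is finitely generated and virtually nilpotent, then every simple $\mathbb{Z}[\Gamma]$-module is finite.
\end{fact}

\begin{prop}\label{Prop:Transitive}
Let $G$ be compactly generated of polynomial growth, and let $X$ be a proximal $G$-flow on which a compact normal subgroup acts transitively. Then $X$ is a point.
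\end{prop}

\begin{proof}
Suppose not. By compactness and Zorn's lemma, there is a minimal compact normal subgroup $K$ acting transitively. By Peter--Weyl, $K$ maps onto a non-trivial compact Lie group $S$, which we can take to be either abelian or non-abelian simple (finite, or connected with trivial center). Let $I$ be the set of $G$-conjugates of the kernel, and set $K' = \bigcap I$. By minimality of $K$, the flow $X/K'$ is not a point. Passing to $G/K'$ and $X/K'$, we may assume that $K'$ is trivial.

\medskip
\emph{Case 1: $S$ is abelian.} Then $K$ is abelian. All points have the same stabilizer in $K$, so after dividing by it, $K$ acts freely. The dual $\widehat K$ is a non-zero discrete $G$-module. Dividing $G$ and $X$ by the annihilator of a non-zero cyclic submodule, we may assume that $\widehat K$ is cyclic. It then has a simple quotient $M$, and $\widehat M\subseteq K$.

Let $N$ be as in Fact~\ref{Fact:Growth}(2). Stabilizers of points of $M$ are open, so $N$ has finite orbits on $M$. Being simple, $M$ is a vector space over a prime field $k$, and it contains a finite-dimensional simple $k[N]$-module. By Clifford's argument, $M = \bigoplus_j M_j$ is the sum of its $N$-isotypic components, which $G$ permutes transitively. Each $M_j$ is a simple $\mathbb{Z}[G_j]$-module, where $G_j\supseteq N$ is its stabilizer, since a proper submodule would induce a proper submodule of $M$. As $N$ acts on $M_j$ through a finite group, $G_j$ acts through a finitely generated virtually nilpotent group. By Fact~\ref{Fact:Hall}, $M_j$ is finite. Therefore
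$$C = \{c\in\widehat M: c|_{M_j} \text{ is non-trivial for every } j\}$$
is a non-empty, compact, conjugation-invariant subset of $K\setminus\{1\}$. Then $\{(x,xc): x\in X, c\in C\}$ is closed, invariant, and disjoint from the diagonal, a contradiction.

\medskip
\emph{Case 2: $S$ is non-abelian simple.} Then $K\cong\prod_{i\in I}K/i$. The set $I$ is countable, so the stabilizer $G_i$ of each $i\in I$ is open. Give each $K/i\cong S$ the same bi-invariant, $\Aut(S)$-invariant metric. For finite $J\subseteq I$, let $|k|_J$ be the largest distance from the identity of a coordinate of $k$ in $J$, and set
$$\delta_J(x,y) = \min\{|k|_J: k\in K,\ xk = y\}.$$
This is a continuous pseudo-metric on $X$, and $\delta_J(xg,yg) = \delta_{gJ}(x,y)$. Fix $x_0\in X$ with stabilizer $L\subsetneq K$. Call $J$ \emph{visible} if $\delta_J\neq 0$, that is, if $L$ does not project onto $\prod_{i\in J}K/i$. Visible sets exist since $L$ is closed, and they are permuted by $G$.

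We claim that there is a visible $J$ whose translates form a hypergraph of bounded degree. This is clear if a singleton is visible, so suppose that none is. A subgroup of a finite product of perfect groups which projects onto every pair of factors is the whole product, so some pair is visible. By Goursat's lemma, a pair is visible iff $L$ projects to the graph of an isomorphism. So the visible pairs define a non-trivial invariant equivalence relation on $I$. Fix $i\in I$, and let $G'\supsetneq G_i$ be the stabilizer of its class.

It is enough to find $g\in G'\setminus G_i$ commensurating $G_i$, for then $J = \{i,gi\}$ works. With $N$ as in Fact~\ref{Fact:Growth}(2), $G_i$ has finite index in $G_iN$. Let $\Lambda$ be the image of $G_i$ in $G/N$, and let $\Gamma$ be a nilpotent subgroup of finite index in the image of $G'$. If $\Gamma\subseteq\Lambda$, any $g\in G'\setminus G_i$ will do. Otherwise $\Lambda\cap\Gamma$ is properly contained in its normalizer in $\Gamma$, and we lift an element of the difference to $G'$. This proves the claim.

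Partition the translates of $J$ into finitely many classes, each consisting of pairwise disjoint sets. Let $c>0$ be the diameter of $\delta_J$. The value $\delta_{gJ}(x_0,x_0k)$ depends only on the coordinates of $k$ in $gJ$, and its maximum is $c$. So for the $r$th class there is $k_r\in K$ with $\delta_{gJ}(x_0,x_0k_r) = c$ for all $gJ$ in that class. Then $\max_r\delta_J(x_0g,x_0k_rg) = c$ for every $g\in G$, contradicting Fact~\ref{Fact:Prox}(1).
\end{proof}

\begin{theorem}\label{Thm:PolyGrowth}
Every compactly generated group of polynomial growth is strongly amenable.
\end{theorem}

\begin{proof}
We induct on the length of the series in Fact~\ref{Fact:Growth}(1). Let $X$ be minimal and proximal, and apply Lemma~\ref{Lem:AlmostIsometric} to $G_1$ to obtain $K$. By Lemma~\ref{Lem:Isometric}, $X/K$ is a $G/G_1$-flow, so it is a point by induction. Now use Proposition~\ref{Prop:Transitive}.
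\end{proof}

\section{Proximal flows from witnesses}

\begin{defin}\label{Def:Witness}
An \emph{$(R,\epsilon)$-witness} is an $R$-separated set $S\subseteq G$ for which there is a constant $L$ with the following property: for all $g,h\in G$, there is $t\in B_L$ with $d(gt,S)\leq\epsilon$ and $d(ht,S)\leq\epsilon$.
\end{defin}

\begin{theorem}\label{Thm:WitnessFlow}
If $G$ has an $(R,\epsilon)$-witness for all $R,\epsilon>0$, then $G$ acts faithfully on $\Pi(G)$.
\end{theorem}

\begin{proof}
Fix $a\neq 1$ in $G$, and rescale $d$ so that $|a|\leq 1/2$. We build a minimal proximal subflow of $\Lip(G)$ on which $a$ acts non-trivially.

\medskip
\emph{Parameters.} Write $\rho(\ell) = \ell^2+2\ell$, and set $\ell_0 = 1$. For $k\geq 1$, choose the following in order.
\begin{itemize}
\item An integer $m_k>\max\big(k+2,\,2\rho(\rho(\ell_{k-1}))\big)$. Set $\Omega_k = B_{m_k}B_{m_k-1}\cdots B_1$ and $r_k = m_k^2+m_k$, so that $\Omega_kB_{m_k}\subseteq B_{r_k}$.
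\item $\epsilon_k\in(0,1)$ with $d(vu,u)\leq 1/k$ for all $v\in B_{\epsilon_k}$ and $u\in B_k$.
\item A $(2r_k,\epsilon_k)$-witness $S_k$, with constant $L_k$.
\item An integer $\ell_k\geq L_k+1+r_k$.
\end{itemize}

\emph{Windows.} We call $s\Omega_k$ a \emph{window} with \emph{level} $k$, \emph{center} $s$, and \emph{margin} $s\Omega_kB_{m_k}$. Given $O\subseteq G$ and $n\geq 0$, form a family $\mathcal{T}_n(O)$ as follows. For $k = n,n-1,\dots,1$ in turn, admit each $s\Omega_k$ with $s\in S_k$ whose margin lies in $O$ and misses all admitted windows of higher level. Since $S_k$ is $2r_k$-separated, the margin of a member also misses the other members of its own level.

Fix $n$. Let $\mathcal{W}_n$ be the forest of windows whose roots are the members of $\mathcal{T}_n(G)$, and in which the children of $c\Omega_j$ are the members of $c\mathcal{T}_{j-1}(\Omega_j)$. A window \emph{cuts} a set if it meets the set without containing it. We note:
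\begin{itemize}
\item[$(*)$] If $O\neq O'\in\mathcal{W}_n$ and the level of $O'$ is at most that of $O$, then $O$ does not cut the margin of $O'$.
\end{itemize}
Indeed, if $O'$ descends from $O$, its margin lies in $O$. Otherwise $O$ and $O'$ descend from, or equal, distinct siblings or roots $O_1$ and $O_1'$. If $O'\neq O_1'$, its margin lies in $O_1'$, which misses $O_1$. If $O' = O_1'$, its level is at most that of $O_1$, so again its margin misses $O_1$.

Recursively, let $P_k$ be a maximal $1$-separated subset of $\Omega_k$ containing $sP_j$ for all $s\Omega_j\in\mathcal{T}_{k-1}(\Omega_k)$. Let $P^n$ be a maximal $1$-separated subset of $G$ containing $sP_j$ for all $s\Omega_j\in\mathcal{T}_n(G)$, and set $\phi_n = d(\cdot,P^n)\in\Lip(G)$. By maximality, $P^n\cap s\Omega_k = sP_k$ for every $s\Omega_k\in\mathcal{W}_n$. As $B_{k+2}\subseteq\Omega_k$, we get $\phi_n(su) = d(u,P_k)$ for $u\in B_{k+1}$. Hence
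\begin{equation}\label{Eq:Pattern}
|\phi_n(xu)-d(u,P_k)|\leq 1/k\quad\text{whenever } s\Omega_k\in\mathcal{W}_n,\ d(x,s)\leq\epsilon_k,\ u\in B_k.
\end{equation}

Fix $k\leq n$, and call a set \emph{clean} if no member of $\mathcal{W}_n$ of level greater than $k$ cuts it.

\medskip
\emph{Claim 1.} If $\ell\in\{\ell_k,\rho(\ell_k)\}$ and $g\in G$, there is $t$ with $tB_\ell\subseteq B_{\rho(\ell)}$ and $gtB_\ell$ clean.

The ball $gB_{\rho(\ell)}$ has diameter less than $m_{k+1}$, so it lies in the margin of any window of level greater than $k$ that it meets. By $(*)$, at most one such window cuts it. If $gB_\ell$ is clean, take $t = 1$. Otherwise this window, say $s\Omega_j$, meets $gB_\ell$ in a point $sb_{m_j}\cdots b_1$ with $b_i\in B_i$. Set $w = sb_{m_j}\cdots b_{\ell+1}$. Then $wB_\ell\subseteq s\Omega_j$ and $d(g,w)\leq\ell+\ell^2$, so $t = g^{-1}w$ works.

\medskip
\emph{Claim 2.} If $gB_{\ell_k}$ is clean, there is $c\in G$ such that $s\Omega_k\in\mathcal{W}_n$ for all $s\in cS_k\cap gB_{L_k+1}$.

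Let $c\Omega_j\in\mathcal W_n$ have the least level $j>k$ among windows containing $gB_{\ell_k}$, and consider its children. If there is no such window, take $c = 1$ and consider the roots. No member of this family of level greater than $k$ meets $gB_{\ell_k}$. For $s$ as in the claim, the margin of $s\Omega_k$ lies in $gB_{\ell_k}$, so $s\Omega_k$ was admitted.

\medskip
\emph{Conclusion.} Let $g,h\in G$. Apply Claim 1 to $g$ with $\ell = \rho(\ell_k)$ to get $t_1$, and then to $ht_1$ with $\ell = \ell_k$ to get $t_2$. Both $gt_1t_2B_{\ell_k}$ and $ht_1t_2B_{\ell_k}$ are clean. Let $c$ and $c'$ be the corresponding elements from Claim 2, and apply the witness property of $S_k$ to $c^{-1}gt_1t_2$ and $c'^{-1}ht_1t_2$ to get $t_3\in B_{L_k}$. With $t = t_1t_2t_3$, both $gt$ and $ht$ are within $\epsilon_k$ of centers of windows of level $k$ in $\mathcal W_n$. Also $|t|\leq T_k := \rho(\rho(\ell_k))+\rho(\ell_k)+L_k$. By (\ref{Eq:Pattern}), the pair $(\phi_n\cdot g,\phi_n\cdot h)$ belongs to
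$$E_k = \{(\psi,\psi'): \exists t\in B_{T_k}\ \forall u\in B_k\ \ |\psi(tu)-\psi'(tu)|\leq 2/k\}.$$
This set is closed and does not depend on $n$. Let $\phi$ be a cluster point of $(\phi_n)$, and let $X$ be a minimal subflow of $\overline{\phi\cdot G}$. Then $X\times X\subseteq E_k$ for every $k$, so $X$ is proximal.

Finally, for every translate $\psi$ of every $\phi_n$, there is $t\in B_1$ with $\psi(t) = 0$ and $\psi(ta) = |a|$. This is a closed condition, so it holds for $\psi\in X$, and then $a$ moves $\psi\cdot t$.
\end{proof}

\section{Constructing witnesses}

For a finite set $F\subseteq G$, define a left-invariant metric by $d_F(g,h) = \max_{f\in F}d(gf,hf)$. The next definition counts the translates of $F$ through a given point.

\begin{defin}\label{Def:Complexity}
Let $N(F,\epsilon)$ be the least $N$ such that for each $f\in F$, the set $\{g: d(gf,f)\leq 1\}$ is covered by $N$ sets of $d_F$-diameter at most $\epsilon$. We say that $(G,d)$ has \emph{low complexity} if for every $\epsilon>0$, there is a sequence of finite $1$-separated sets $F$ with $|F|\to\infty$ and $\log N(F,\epsilon) = o(|F|)$.
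\end{defin}

We make three observations.
\begin{enumerate}
\item[(N1)] If $F'\subseteq F$, then $N(F',\epsilon)\leq N(F,\epsilon)$.
\item[(N2)] For each $r$ there is a constant $c_r$ such that for all $h\in G$, the set $\{g: d(gF,hF)\leq r\}$ is covered by $c_r|F|^2N(F,\epsilon)$ sets of $d_F$-diameter at most $\epsilon$. To see this, cover $B_r$ by $c_r$ balls of radius $1$, and note that $\{g: d(gf,y)\leq 1\}$ is a left translate of $\{g: d(gf,f)\leq 1\}$.
\item[(N3)] Given a finite $D\subseteq G$ and $\epsilon>0$, there are $c,\epsilon'>0$ with $N(FD,\epsilon)\leq cN(F,\epsilon')$ for all $F$. Choose $\epsilon'$ with $b^{-1}B_{\epsilon'}b\subseteq B_\epsilon$ for all $b\in D$, and argue as for (N2).
\end{enumerate}

\begin{lemma}\label{Lem:Rigid}
Suppose $\Bd(G)$ is trivial. For every compact $C\subseteq G$ and $\epsilon>0$, there is a finite $D\subseteq G$ containing $1$ such that if $b^{-1}kb\in C$ for all $b\in D$, then $|k|<\epsilon$.
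\end{lemma}

\begin{proof}
The compact sets $\{k\in C: |k|\geq\epsilon,\ b^{-1}kb\in C\}$, for $b\in G$, have empty intersection.
\end{proof}

\begin{theorem}\label{Thm:Witness}
Suppose $\Bd(G)$ is trivial and $(G,d)$ has low complexity. Then $G$ has $(R,\epsilon)$-witnesses for all $R,\epsilon>0$. In particular, $G$ acts faithfully on $\Pi(G)$.
\end{theorem}

\begin{proof}
Fix $R\geq 1$ and $\epsilon\in(0,1)$; we produce an $(R,3\epsilon)$-witness. Apply Lemma~\ref{Lem:Rigid} with $C = B_{R+3}$ to get $D$, say with $D\subseteq B_r$. Every finite $1$-separated set has a $(2R+6+4r)$-separated subset containing a fixed proportion of it. So by (N1) and (N3), there are $(2R+6+4r)$-separated sets $F$ with $n := |F|\to\infty$ and $N(FD,\epsilon) = e^{o(n)}$. We take $n$ large. Set $p = (|D|+1)^{-2}$ and $\theta = p/6$.

\medskip
\emph{Step 1.} We find a $(2R+2)$-separated $Q\subseteq FD$ with $|Q|\geq \theta n$ such that every $g\in G$ satisfies one of the following.
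\begin{enumerate}
\item[(i)] $d(gq,q)\leq 2\epsilon$ for some $q\in Q$.
\item[(ii)] $d(gq,Q)>R+2$ for at least $\theta n$ points $q\in Q$.
\end{enumerate}
Independently for each $f\in F$, let $Q\cap fD$ be empty or a singleton, with all $|D|+1$ options equally likely. Any such $Q$ is $(2R+2)$-separated.

Fix $g\in G$. For each $f\in F$, apply the choice of $D$ to $f^{-1}gf$ to get $q_f\in fD$ such that $d(gq_f,q_f)$ is either less than $\epsilon$ or greater than $R+3$. By the separation of $F$, there is at most one $f^*\in F$ with $d(gq_f,f^*D)\leq R+3$, and the partial map $f\mapsto f^*$ is injective. Let $A_f$ be the event that $q_f\in Q$ and, if $f^*$ is defined and differs from $f$, that $Q\cap f^*D = \emptyset$. On $A_f$, we have $d(gq_f,q_f)<\epsilon$ or $d(gq_f,Q)>R+3$.

Each $A_f$ has probability at least $p$ and shares a random choice with at most two others, so at least $n/3$ of these events are mutually independent. By the Chernoff bound, with probability at least $1-e^{-pn/24}$, at least $\theta n$ of the $A_f$ occur.

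By (N2), the set $Y = \{g: d(gFD,FD)\leq R+2\}$ has a subset of size $e^{o(n)}$ which is $\epsilon$-dense for $d_{FD}$. For large $n$, some $Q$ succeeds for all members of this subset. Then $|Q|\geq\theta n$, and every $g\in Y$ satisfies (i) or (ii). Every $g\notin Y$ satisfies (ii).

\medskip
\emph{Step 2.} Say $Q\subseteq B_s$. Set $M = 4s+2R+4$, let $A\subseteq G$ be a maximal $M$-separated set, and set $S_0 = AQ$. Then $S_0$ is $R$-separated. We extend it to an $R$-separated set $S$ with $d(gQ,S)\leq 3\epsilon$ for every $g\in G$.

Each $gQ$ comes within $R+2$ of at most one of the sets $aQ$ with $a\in A$. Applying Step 1 to $a^{-1}g$, we see that either $d(gQ,S_0)\leq 2\epsilon$, or at least $\theta n$ points of $gQ$ have distance greater than $R+2$ from $S_0$. Call $g$ \emph{free} in the second case.

Let $\Lambda\subseteq G$ be a maximal $\epsilon$-separated set. Each ball of radius $R$ contains at most $\beta$ points of $\Lambda$, with $\beta$ independent of $n$. Toss a fair coin at each $\lambda\in\Lambda$ with $d(\lambda,S_0)>R$. Let $S_1$ be the set of heads having no other head within distance $R$. Then $S = S_0\cup S_1$ is $R$-separated.

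Let $\Gamma\subseteq G$ be a maximal $\epsilon$-separated set for $d_Q$. Given a free $g\in\Gamma$, choose a member of $\Lambda$ within $\epsilon$ of each point of $gQ$ at distance greater than $R+2$ from $S_0$. Let $E_g$ be the event that none of the chosen points lies in $S_1$. These points carry coins and are $2R$-separated, so $E_g$ has probability at most $(1-2^{-\beta})^{\theta n}$. The event $E_g$ depends only on coins within $R+1$ of $gQ$. By (N1) and (N2), it shares coins with only $e^{o(n)}$ other events. For large $n$, the Lov\'asz local lemma (\cite{AS}, Ch.\ 5) and compactness give an outcome in which no $E_g$ occurs. Then $d(gQ,S)\leq 2\epsilon$ for all $g\in\Gamma$, so $d(gQ,S)\leq 3\epsilon$ for all $g\in G$.

\medskip
To see that $S$ is a witness, let $g,h\in G$. Find $t\in B_M$ with $gt\in A$, and then $q\in Q$ with $d(htq,S)\leq 3\epsilon$. We have $gtq\in S_0$ and $tq\in B_{M+s}$.
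\end{proof}

\section{Strongly amenable locally compact groups}

It remains to verify low complexity. Given a symmetric $\Sigma\subseteq G$, call $E\subseteq G$ \emph{$\Sigma$-connected} if the graph joining $x,y\in E$ when $x^{-1}y\in\Sigma$ is connected.

\begin{lemma}\label{Lem:Chain}
For compact symmetric $\Sigma$ and $\epsilon>0$, there is $C = C(\Sigma,\epsilon)$ with $N(E,\epsilon)\leq C^{|E|}$ for every finite $\Sigma$-connected $E$.
\end{lemma}

\begin{proof}
Let $\kappa$ map each point of $G$ to a point within distance $\epsilon/2$ in a fixed maximal $\epsilon/2$-separated set. Fix $f\in E$. If $d(gf,f)\leq 1$, there are boundedly many possibilities for $\kappa(gf)$. If $x^{-1}y\in\Sigma$, then $\kappa(gx)$ leaves boundedly many possibilities for $\kappa(gy)$. Following a spanning tree, there are at most $C^{|E|}$ possible tuples $(\kappa(gx))_{x\in E}$. Elements with the same tuple have $d_E$-distance at most $\epsilon$.
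\end{proof}

\begin{prop}\label{Prop:LowComplexity}
Suppose $G$ is non-trivial and $\Bd(G)$ is trivial.
\begin{enumerate}
\item If $G$ is a Lie group, then $G$ has low complexity.
\item If $G$ is compactly generated, then $G\times G$ has low complexity for the maximum metric.
\item If $G$ is compactly generated, amenable, and unimodular, then $G$ has low complexity.
\end{enumerate}
\end{prop}

\begin{proof}
Note that $G$ has no non-trivial compact normal subgroup, so is not compact. Fix $\epsilon>0$.

\medskip
(1) If $G$ is discrete, then $N(F,\epsilon)\leq|B_1|$ for all $F$. Otherwise there is $u\in G^\circ$ generating an infinite discrete subgroup with $\mathrm{Ad}(u)$ unipotent. Indeed, if $G^\circ$ is semisimple, then it is non-compact, and we use the nilpotent factor of an Iwasawa decomposition. If not, the last non-trivial term of the closed derived series of the radical is a normal vector subgroup, and we take $u$ in it.

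Replacing $u$ by a power, we may assume that $F = \{u^j: 0\leq j<n\}$ is $1$-separated for every $n$. For $f\in F$ and $b,b'\in B_1$, we have
$$d_F(fbf^{-1},fb'f^{-1})\leq\max_{|j|<n}|u^{-j}b^{-1}b'u^j|.$$
As $\|\mathrm{Ad}(u^j)\|$ grows polynomially, $B_1$ can be covered by polynomially many sets on which the right side is at most $\epsilon$. So $N(F,\epsilon)$ is polynomially bounded in $n$.

\medskip
For the other two items, fix a compact symmetric generating set $\Sigma\supseteq B_1$.

\medskip
(2) Taking every second point of a geodesic in the word metric gives a $1$-separated set $F$ of size $n$ inside a $\Sigma$-connected set of size $2n$. Then $F\times F$ is $1$-separated of size $n^2$, while $N(F\times F,\epsilon)\leq N(F,\epsilon)^2\leq C^{4n}$ by Lemma~\ref{Lem:Chain}.

\medskip
(3) Let $\mu$ be Haar measure. By Fact~\ref{Fact:Growth}(1), $G$ does not have polynomial growth, so we can choose $r\geq 1$ with $r/\mu(\Sigma^r)$ as small as we like. Apply Lemma~\ref{Lem:Rigid} to $\Sigma^{4r+1}$ and $\epsilon$ to get $D$, say with $D\subseteq\Sigma^s$.

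As $G$ is amenable and unimodular, there is a non-empty compact $A$ with $\mu(A\Sigma^{s+r})\leq 2\mu(A)$ \cite{EG}. The $\Sigma^{2(s+r)}$-connected components $A_i$ of $A$ are compact and finite in number, and the sets $A_i\Sigma^{s+r}$ are disjoint. So one component satisfies the same inequality, and we replace $A$ by it. Then $A\Sigma^s$ is $\Sigma^{2r}$-connected.

Let $F$ be a maximal $1$-separated subset of $A$. Let $E\subseteq A\Sigma^s$ be maximal with the sets $e\Sigma^r$ pairwise disjoint. Then $A\Sigma^s\subseteq E\Sigma^{2r}$, and
\begin{equation}\label{Eq:Net}
|E|\,\mu(\Sigma^r)\leq 2\mu(A)\leq 2\mu(B_1)|F|.
\end{equation}
Fix $f\in F$. The set $E\cup\{f\}$ is $\Sigma^{6r}$-connected, so it lies in a $\Sigma$-connected set of size at most $7r|E|$. By Lemma~\ref{Lem:Chain}, the set $\{g: d(gf,f)\leq 1\}$ is covered by $C^{7r|E|}$ sets of $d_E$-diameter at most $1$, where $C = C(\Sigma,1)$.

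These sets have $d_F$-diameter at most $\epsilon$. Indeed, suppose $d_E(g,h)\leq 1$, and set $k = g^{-1}h$. Then $e^{-1}ke\in\Sigma$ for all $e\in E$, so $x^{-1}kx\in\Sigma^{4r+1}$ for all $x\in FD\subseteq E\Sigma^{2r}$. By the choice of $D$, we get $|x^{-1}kx|<\epsilon$ for all $x\in F$. Using (\ref{Eq:Net}), we conclude that
$$\frac{\log N(F,\epsilon)}{|F|}\leq 14\,\mu(B_1)\log C\cdot\frac{r}{\mu(\Sigma^r)}.$$
The right side can be made arbitrarily small, and then $|F|$ is large by (\ref{Eq:Net}).
\end{proof}

\begin{theorem}\label{Thm:Main}
Let $G$ be a compactly generated locally compact group. The following are equivalent.
\begin{enumerate}
\item $G$ has polynomial growth.
\item $G$ is unimodular and strongly amenable.
\item $G\times G$ is strongly amenable.
\end{enumerate}
If $G$ is a Lie group or is almost connected, these hold iff $G$ is strongly amenable.
\end{theorem}

\begin{proof}
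If $G$ has polynomial growth, then so does $G\times G$. So (1) implies the other conditions by Theorem~\ref{Thm:PolyGrowth} and Fact~\ref{Fact:Growth}(3).

Suppose (1) fails, and let $Q$ be as in Proposition~\ref{Prop:Quotient}. We combine Theorem~\ref{Thm:Witness} with Proposition~\ref{Prop:LowComplexity}. First, $Q\times Q$ is not strongly amenable, so (3) fails. If (2) held, then $Q$ would be amenable and unimodular, hence not strongly amenable, a contradiction. Finally, if $G$ is Lie or almost connected, then $Q$ is a Lie group; in the latter case we use the Gleason--Yamabe theorem and the absence of compact normal subgroups in $Q$. So neither $Q$ nor $G$ is strongly amenable.
\end{proof}

\begin{theorem}\label{Thm:Lie}
A Lie group $G$ acts faithfully on $\Pi(G)$ iff $\Bd(G)$ is trivial. Hence $G$ is strongly amenable iff each non-trivial quotient of $G$ has a non-trivial bounded element.
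\end{theorem}

\begin{proof}
If $\Bd(G)$ is trivial, use Theorem~\ref{Thm:Witness} and Proposition~\ref{Prop:LowComplexity}. Otherwise, by Lemmas~\ref{Lem:ClosedBounded} and \ref{Lem:AlmostIsometric}, $G$ has a non-trivial normal subgroup which is isometric or compact. A non-trivial compact Lie group has a non-trivial closed characteristic subgroup which is finite or connected semisimple. Such a subgroup has compact automorphism group, so is isometric. By Lemma~\ref{Lem:Isometric}, the action on $\Pi(G)$ is not faithful. For the second statement, apply the first to the quotients of $G$.
\end{proof}

\begin{cor}\label{Cor:Dichotomy}
Let $G$ be a compactly generated Lie group. Then $\Pi(G)$ is either a point, or is non-metrizable with all orbits meager.
\end{cor}

\begin{proof}
In a minimal flow, every orbit is meager or comeager. So by Fact~\ref{Fact:Zucker}(2), if the second alternative fails, then $\Pi(G)$ has a comeager orbit. By Corollary~\ref{Cor:Comeager} and Fact~\ref{Fact:Zucker}(3), $G$ has a closed, cocompact, strongly amenable subgroup $H$. This is a compactly generated Lie group, so it has polynomial growth. Then so does $G$, and $\Pi(G)$ is a point.
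\end{proof}

\section{Groups acting on trees}

Let $T$ be a regular tree of finite degree at least $3$, with $\Aut(T)$ acting on the left. Fix an end $\xi$ and a height function increasing towards $\xi$. The level sets of the height are the horocycles. Let $P$ be the stabilizer of $\xi$, and let $W\subseteq P$ be the subgroup preserving height, so that $P/W\cong\mathbb{Z}$.

For a vertex $v$, let $T_v$ be the set of vertices whose ray to $\xi$ contains $v$, and let $K_v\subseteq W$ consist of the automorphisms fixing every vertex outside $T_v$. We have $gK_vg^{-1} = K_{gv}$ for $g\in P$. The groups $K_v$ form a directed family, and their union is dense in $W$.

The idea of the next proof is that these groups let us spoil the agreement between two points at one location after another.

\begin{theorem}\label{Thm:Tree}
The groups $P$ and $W$ are strongly amenable.
\end{theorem}

\begin{proof}
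Let $G\in\{P,W\}$, and let $X$ be a minimal proximal $G$-flow. If $W$ fixes a point, then being normal it acts trivially. As $G/W$ is abelian, $X$ is then a point by Lemma~\ref{Lem:Isometric}. So suppose that $W$ has no fixed point.

By compactness, there is a vertex $o$ such that $K_o$ has no fixed point. By compactness again, there is a continuous pseudo-metric $\delta$ on $X$ for which every $K_o$-orbit has diameter greater than $4$. Choose $R$ so that $\delta(z,zu)\leq 1$ whenever $z\in X$ and $u\in G$ fixes the ball of radius $R$ around $o$ pointwise. Let $V$ be a maximal $R$-separated subset of the orbit $Go\subseteq T$. For $v\in V$, pick $g_v\in G$ with $g_vo = v$. Then $G = \bigcup_{v\in V}g_vC$, where $C$ is the compact set of elements moving $o$ by at most $R$.

Fix $x\in X$ and distinct $v_1,\dots,v_n\in V$, listed in order of non-increasing height. Write $g_i = g_{v_i}$. We choose $k_i\in K_{v_i}$ successively so that
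$$\delta(xg_i,\,xk_1\cdots k_ig_i)\geq 2.$$
This is possible because as $k_i$ ranges over $K_{v_i} = g_iK_og_i^{-1}$, the point $xk_1\cdots k_ig_i$ ranges over a $K_o$-orbit.

If $j>i$, then $v_i\notin T_{v_j}$, so the distance from $v_i$ to $T_{v_j}$ is greater than $R$. Hence $g_i^{-1}k_{i+1}\cdots k_ng_i$ fixes the ball of radius $R$ around $o$ pointwise. It follows that $y = xk_1\cdots k_n$ satisfies $\delta(xg_i,yg_i)\geq 1$ for all $i\leq n$.

By compactness, there is $y\in X$ with $\delta(xg_v,yg_v)\geq 1$ for all $v\in V$. The orbit of $(x,y)$ then lies in the compact set $\{\delta\geq 1\}\cdot C\subseteq X\times X$, which misses the diagonal. This contradicts proximality.
\end{proof}

\begin{cor}\label{Cor:Tree}\mbox{}
\begin{enumerate}
\item $P$ is a compactly generated, strongly amenable group of exponential growth with $\Bd(P)$ trivial, and $P\times P$ is not strongly amenable.
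\item $\Pi(\Aut(T))\cong\partial T$.
\item Every minimal $W$-flow which is proximal or distal is a point, although $W$ acts freely on $M(W)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The group $P$ acts properly and vertex-transitively on $T$, so it is compactly generated of exponential growth. A bounded element moves all vertices a bounded distance, so fixes every end and is trivial. Now use Theorems~\ref{Thm:Main} and \ref{Thm:Tree}.

(2) The flow $\partial T\cong P\backslash\Aut(T)$ is minimal and proximal, so Theorem~\ref{Thm:Comeager} applies.

(3) A continuous finite-dimensional unitary representation of the totally disconnected group $W$ has open kernel. The kernel contains $K_v$ for all but finitely many $v$ in each horocycle. As $W$ is transitive on horocycles, it contains every $K_v$, so the representation is trivial. Hence $W$ has no non-trivial minimal equicontinuous flow, and by the Furstenberg structure theorem (\cite{Aus}, Ch.\ 7), no non-trivial minimal distal flow. Every locally compact group acts freely on its universal minimal flow \cite{Ve}.
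\end{proof}

Among compactly generated groups, Theorem~\ref{Thm:Main} leaves open only non-unimodular ones. We do not know whether trees account for all of the exceptions.

\begin{que}\label{Que:Trees}
Suppose $G$ is compactly generated and strongly amenable, but does not have polynomial growth. Must some quotient of $G$ act properly and cocompactly on a locally finite tree with infinitely many ends?
\end{que}

\begin{thebibliography}{MNT}

\bibitem[AS]{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem[AKL]{AKL} O. Angel, A. S. Kechris, and R. Lyons, Random orderings and unique ergodicity of automorphism groups, \emph{J. Eur. Math. Soc.} \textbf{16} (2014).

\bibitem[Au]{Aus} J. Auslander, \emph{Minimal Flows and Their Extensions}, North-Holland, 1988.

\bibitem[BZ]{BZ} G. Basso and A. Zucker, Topological groups with tractable minimal dynamics, arXiv:2412.05659.

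\bibitem[Be]{Be} A. Bernshteyn, A short proof of Bernoulli disjointness via the local lemma, \emph{Proc. Amer. Math. Soc.} \textbf{148} (2020).

\bibitem[CH]{CH} Y. Cornulier and P. de la Harpe, \emph{Metric Geometry of Locally Compact Groups}, European Mathematical Society, 2016.

\bibitem[EG]{EG} W. R. Emerson and F. P. Greenleaf, Covering properties and F{\o}lner conditions for locally compact groups, \emph{Math. Z.} \textbf{102} (1967).

\bibitem[FTV]{FTV} J. Frisch, O. Tamuz, and P. Vahidi Ferdowsi, Strong amenability and the infinite conjugacy class property, \emph{Invent. Math.} \textbf{218} (2019).

\bibitem[G1]{G1} S. Glasner, \emph{Proximal Flows}, Lecture Notes in Mathematics 517, Springer, 1976.

\bibitem[G2]{G2} S. Glasner, Proximal flows of Lie groups, \emph{Israel J. Math.} \textbf{45} (1983).

\bibitem[Gu]{Gu} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, \emph{Bull. Soc. Math. France} \textbf{101} (1973).

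\bibitem[Ha]{Ha} P. Hall, On the finiteness of certain soluble groups, \emph{Proc. London Math. Soc.} (3) \textbf{9} (1959).

\bibitem[L1]{L1} V. Losert, On the structure of groups with polynomial growth, \emph{Math. Z.} \textbf{195} (1987).

\bibitem[L2]{L2} V. Losert, On the structure of groups with polynomial growth II, \emph{J. London Math. Soc.} (2) \textbf{63} (2001).

\bibitem[MNT]{MNT} J. Melleray, L. Nguyen Van Th\'e, and T. Tsankov, Polish groups with metrizable universal minimal flows, \emph{Int. Math. Res. Not.} (2016).

\bibitem[RW]{RW} C. D. Reid and P. R. Wesolek, The essentially chief series of a compactly generated locally compact group, \emph{Math. Ann.} \textbf{370} (2018).

\bibitem[St]{St} R. A. Struble, Metrics in locally compact groups, \emph{Compositio Math.} \textbf{28} (1974).

\bibitem[Ve]{Ve} W. A. Veech, Topological dynamics, \emph{Bull. Amer. Math. Soc.} \textbf{83} (1977).

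\bibitem[Wa]{Wa} S. P. Wang, Compactness properties of topological groups, \emph{Trans. Amer. Math. Soc.} \textbf{154} (1971).

\bibitem[WY]{WY} T. S. Wu and Y. K. Yu, Compactness properties of topological groups, \emph{Michigan Math. J.} \textbf{19} (1972).

\bibitem[Z]{Z} A. Zucker, Maximally highly proximal flows, \emph{Ergodic Theory Dynam. Systems} \textbf{41} (2021). Numbering follows the version of October 2019.

\end{thebibliography}

\end{document}
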